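# Hilbert modular forms of partial weight one and $p$-adic Hodge theory

Claude

*Autonomous unpublished manuscript*

Let $\rho$ be the $p$-adic Galois representation of a Hilbert newform. If all the weights are at least 2, the restriction of $\rho$ to a decomposition group above $p$ is described by the local Langlands correspondence. This is a theorem of Saito [Sa], whose assumption in even degree was removed by Kisin and Skinner [K], [Sk]. If some but not all of the weights are 1, then $\rho$ is obtained by congruences [J] and is not known to be motivic. Compatibility at $p$ has then been obtained for principal series with distinct characters, by interpolating crystalline periods ([N] Remark 1.5, [BP]). In this paper we prove it for all weights $\ge1$, including the monodromy operator. There is no condition on $p$, on the local component or on the residual representation.

We recover the forms of partial weight one from completed cohomology by a complex built from a Dirac operator and the Sen operator. The entries of the Sen operator at the weight one embeddings are homotopic to zero on this complex, and this leads to potential semi-stability. The main point is that the monodromy operator does not vanish at a special place. For this we apply the same complex to a patched representation. If $\rho$ were crystalline there, the patched module would be supported along a crystalline deformation with moving Frobenius eigenvalues. The Steinberg representation does not allow such a deformation.

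The main result is stated in Section 1 and reduced to Claim 1. Completed cohomology is prepared in Section 2, where Proposition 1 is admitted. The Dirac complex is defined in Section 3 and computed in Section 4. Section 5 proves the first half of Claim 1. After studying local deformation rings in Section 6 and patching in Section 7, we prove the second half in Section 8. Proposition 1 is proved in Section 9.

The relation between weight one forms and the Sen operator is due to Pan [P1]; see also [BCGP]. The algebra of the Dirac operator is that of Parthasarathy and Kostant (see [HP]). Lemma 2 follows [DPS], and Lemma 5 adapts the method of Jiang and Pan [JP]. The use of partially classical families comes from Ding [Di], and patching without residual hypotheses from [P2] and [NT]. Analogues of Proposition 1 and Lemma 1 appear in [AHTW]; the former refines the vanishing theorems of [CS] and [CT].

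## 1. Galois representation of a Hilbert modular form: Main result

Let $F$ be a totally real field of degree $g$. Fix a prime $p$, put $C=\mathbb C_p$ and fix an isomorphism $\mathbb C\simeq C$. The set $I$ of real embeddings of $F$ becomes the disjoint union of the sets $I_{\mathfrak p}$ of embeddings $F_{\mathfrak p}\to C$, for $\mathfrak p\mid p$.

A multiweight $k=((k_\tau)_{\tau\in I},w)$ consists of integers with $k_\tau\equiv w \bmod 2$. It is *regular* if all $k_\tau\ge2$. Let $\pi$ be a cuspidal automorphic representation of $GL_2(\mathbb A_F)$ of multiweight $k$, with all $k_\tau\ge1$. This means that $\pi_\tau$ is the discrete series of weight $k_\tau$, or its limit if $k_\tau=1$, with central character $z\mapsto z^{2-w}$. Let $\omega$ be the central character of $\pi$.

For a finite place $\mathfrak r$, put $\sigma(\pi_{\mathfrak r})=\mathrm{rec}(\pi_{\mathfrak r}\otimes|\det|^{-1/2})$. If $\pi_{\mathfrak r}$ is unramified, the geometric Frobenius has characteristic polynomial $X^2-T_{\mathfrak r}X+N\mathfrak r\,S_{\mathfrak r}$ on it. (Our $\pi$ is dual to the $\pi_f$ of [Sa].)

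Hodge–Tate weights are the jumps of the Hodge filtration. A representation of $G_{\mathfrak p}=\mathrm{Gal}(\bar F_{\mathfrak p}/F_{\mathfrak p})$ *has weight $k$* if its $\tau$-weights are $\frac{w-k_\tau}2$ and $\frac{w+k_\tau}2-1$ for all $\tau\in I_{\mathfrak p}$. On $D_{\rm st}$, "Frobenius" means the linear map $\varphi^{[\mathbb F_{\mathfrak p}:\mathbb F_p]}$.

**Theorem 0.** (1) ([J], see [N] §1) *There is an irreducible, totally odd representation $\rho=\rho_\pi$ of $G_F$ such that $WD(\rho_{\mathfrak r})^{\rm ss}\simeq\sigma(\pi_{\mathfrak r})^{\rm ss}$ for all $\mathfrak r\nmid p$. If all $k_\tau=1$, it is a twist of an Artin representation.*

(2) ([Sa], [K], [Sk]) *Theorem 1 below holds if $k$ is regular.*

Our main result is the following.

**Theorem 1.** *Let $\pi$ be of multiweight $k$ with all $k_\tau\geq1$, and let $\mathfrak p\mid p$. Then $\rho_{\mathfrak p}=\rho|_{G_{\mathfrak p}}$ is potentially semi-stable of weight $k$, and there is an isomorphism of Weil–Deligne representations*
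$$WD(\rho_{\mathfrak p})^{F\text{-ss}}\simeq\sigma(\pi_{\mathfrak p}).$$

*Remark.* Non-CM forms of partial weight one with a special component exist [MS]. Theorem 1 implies that the monodromy filtration of $WD(\rho_{\mathfrak p})$ is pure of weight $w-1$ whenever $\pi_{\mathfrak p}$ is in the discrete series. For a principal series, this purity is the Ramanujan conjecture, which we do not prove. Nor do we prove that the Frobenius is semi-simple.

Put $I_1=\{\tau:k_\tau=1\}$, $I_2=I\setminus I_1$ and $d=\#I_1$. We will prove the following.

**Claim 1.** *Assume that $d>0$, that $\#I_2$ is even and positive, and that $\rho$ is irreducible on every open subgroup. Assume that every $\pi_{\mathfrak p}$, $\mathfrak p\mid p$, has Iwahori fixed vectors, and choose an eigenvalue $\alpha_{\mathfrak p}$ of $U_{\mathfrak p}$ on them.*

(1) *Each $\rho_{\mathfrak p}$ is semi-stable of weight $k$, and $\alpha_{\mathfrak p}$ is an eigenvalue of its Frobenius.*

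(2) *If $\mathfrak v\mid p$ and $\pi_{\mathfrak v}$ is special, then $\rho_{\mathfrak v}$ is not crystalline.*

We show that Claim 1 implies Theorem 1. By Theorem 0 we may assume $d>0$.

If $\rho$ is induced, then $\pi$ is isomorphic to a quadratic twist of itself. It is therefore induced from a Hecke character, and class field theory applies. If $\rho$ has finite projective image, a Tate twist of it has finite image. The usual comparison of functional equations (cf. [DS] §4) then shows that $\pi$ and $\rho$ correspond at every place, finite or infinite.

In the remaining case $\rho$ is irreducible on every open subgroup. Hence $I_2\neq\emptyset$, and solvable base changes of $\pi$ are cuspidal. A solvable totally real base change achieves the assumptions of Claim 1. So $\rho_{\mathfrak p}$ is de Rham of weight $k$, and $N\ne0$ if $\pi_{\mathfrak p}$ is special.

It remains to compare semi-simplifications. This suffices because $\pi_{\mathfrak p}$ is generic, so that $\sigma(\pi_{\mathfrak p})^{\rm ss}$ admits no $N\neq0$ unless $\pi_{\mathfrak p}$ is special. If $\pi_{\mathfrak p}$ has Iwahori fixed vectors, we take the base change split at $\mathfrak p$. Then (1) and the known determinant give the result.

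In general we compare the traces of an element $\gamma$ of positive degree in the Weil group. Choose a solvable totally real Galois extension $F''/F$ with two properties at a place above $\mathfrak p$. First, $\sigma(\pi_{\mathfrak p})^{\rm ss}$ becomes unramified. Second, the group generated by the image of $\gamma$ meets the inertia group trivially. Let $F'$ be the fixed field of this image. By cyclic descent from $F''$ and twisting, $\rho|_{G_{F'}}=\rho_{\pi'}$ for some $\pi'$ over $F'$. By Theorem 0 (1) for a prime other than $p$, the representation $\sigma(\pi'_{\mathfrak p'})^{\rm ss}$ is the restriction of $\sigma(\pi_{\mathfrak p})^{\rm ss}$, which is unramified. The previous case, applied to $\pi'$, gives the equality of the traces of $\gamma$.

Thus Theorem 1 is reduced to Claim 1.

## 2. Completed cohomology of a quaternionic Shimura variety

We keep the assumptions of Claim 1. All multiweights will have the same $w$, which is odd. Let $L\subset C$ be a sufficiently large finite extension of $\mathbb Q_p$, with integer ring $O$.

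Let $B$ be the quaternion algebra over $F$ ramified exactly at $I_2$. Put $G=B^\times$, with center $Z$, and $G_p=\prod_{\mathfrak p\mid p}GL_2(F_{\mathfrak p})$, with Iwahori subgroup $\mathrm{Iw}$. The Shimura varieties $X_K$ of $G$ are proper of dimension $d$. Put $Y_K=X_K/Z(\mathbb A_f)$. Define a character $\psi$ of $Z(\mathbb A_f)/Z(\mathbb Q)$ and, for regular $k'$, a representation $W_{k'}$ by
$$\psi(z)=\omega(z)N_{F/\mathbb Q}(z_p)^{2-w},\qquad W_{k'}=\bigotimes_{\tau\in I}\mathrm{Sym}^{k'_\tau-2}\otimes{\det}^{(w-k'_\tau)/2}.$$

Choose a prime $\ell\neq p$ that splits completely in $F$ and at which $\pi$ is unramified. Choose a tame level $K^p$, neat and with neat image in the adjoint group, such that $\pi^{K^p}\ne0$ and $K^p$ is hyperspecial at $\ell$. Let $S$ be a finite set of finite places, containing those above $p\ell$, outside which $K^p$ is hyperspecial. Put
$$\eta_0=\prod_{\mathfrak l\mid\ell}\bigl(T_{\mathfrak l}^2S_{\mathfrak l}^{-1}-(\ell+1)^2\bigr)^d .$$
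Since $\pi_{\mathfrak l}$ is generic, $\eta_0(\pi)\neq0$.

**Proposition 1.** *Let $K=K_\ell K^\ell$ be neat modulo the center, with $K_\ell$ hyperspecial. Let $\mathcal L$ be a local system of finite $O$-modules on $X_K$ or $Y_K$ that becomes constant on $\varprojlim_{K^\ell}X_{K_\ell K^\ell}$. Then $\eta_0$ kills $H^i(\mathcal L)$ for $i\neq d$.*

The proof is given in Section 9. A map is an *$\eta$-isomorphism* if its kernel and cokernel are killed by a power of $\eta$.

Let $Q$ be a finite set of primes outside $S$. Let $\Gamma_Q$ be the Galois group over $F$ of the maximal pro-$p$ extension, unramified outside $S\cup Q\cup\infty$, of the field cut out by $\bar\rho^{\rm ss}$. More generally, let $\Gamma$ be a topologically finitely generated profinite group with a surjection to $\Gamma_\emptyset$ and compatible maps from the $G_{\mathfrak r}$, $\mathfrak r\in S$. Let $R=R(\Gamma)$ be the pseudodeformation ring of $\bar\rho^{\rm ss}$ with determinant $\det\rho$. It is noetherian. The completion of $R[1/p]$ at an absolutely irreducible point is the usual deformation ring [Ch].

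The universal Cayley–Hamilton algebra is finite over $R$. Over each affinoid of $(\mathrm{Spf}\,R)^{\rm rig}$, Sen's theory for Banach algebras gives a Sen operator in it, with coefficients in $C$ ([JP] §§2.1–2.2). Let $\Theta_\tau$ be twice the traceless part of the Sen operator at $\tau$. Thus $\Theta_\tau^2$ is an analytic function.

Let $\Pi$ be an admissible unitary Banach representation of $G_p$ over $L$ with central character $\psi$. Suppose it has a commuting continuous action of $R$, extended to a finitely generated $R$-algebra $\mathbf R$. Let $\mathfrak m$ be a maximal ideal of $\mathbf R[1/p]$ above the point $\rho$. We call $\Pi$ *good* if there is $\eta\in\mathbf R$, not in $\mathfrak m$, with the following properties.

- **(G1)** As an $\mathrm{Iw}$-endomorphism, $\eta$ factors through a finite sum of copies of $\mathcal C(\mathrm{Iw},\psi)$, the space of continuous functions with central character $\psi$.
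- **(G2)** Let $k'$ be regular, and let $\Sigma_{k'}$ be the set of closed points of $\mathrm{Spec}\,R[1/p]$ that are semi-stable of weight $k'$ at all places above $p$. Let $a\in R[U_{\mathfrak p}]$ be divisible, at every point of $\Sigma_{k'}$, by the characteristic polynomial of the Frobenius at $\mathfrak p$. Then $\eta a$ kills $(\Pi\otimes W_{k'})^{\rm Iw}$.

Condition (G1) says that $\eta$ kills every $\mathrm{Ext}^1(\Pi',\Pi)$ in the category of admissible $\mathrm{Iw}$-representations with central character $\psi$.

**Lemma 1.** *Let $\Pi$ be good and $k'$ regular. Then $\Theta_\tau^2=(k'_\tau-1)^2$ on $\eta(\Pi\otimes W_{k'})^{\rm Iw}$. Let $A$ be a local factor of the algebra generated by $R$ and the $U_{\mathfrak p}$ on this space, with absolutely irreducible residual representation. Then $\rho_A$ is semi-stable of weight $k'$ at each $\mathfrak p$, and $U_{\mathfrak p}$ is a root of the characteristic polynomial of its Frobenius.*

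*Proof.* By (G2), $R$ acts through the reduced quotient $R'$ defined by $\Sigma_{k'}$. Consider the $R'$-module spanned by the translates of the trace function $\Gamma\to R'$. It is finite, and it embeds in the product of the corresponding lattices at the points of $\Sigma_{k'}$. So its finite quotients are subquotients of semi-stable representations with weights in a fixed interval. By Liu's theorem [L], every point of $R'[1/p]$ is semi-stable with weights in that interval.

Hence $\Theta_\tau^2$ is locally constant on the reduced space $(\mathrm{Spf}\,R')^{\rm rig}$. Each connected component meets $\Sigma_{k'}$ ([dJ] 7.3.5), which proves the first assertion.

On the absolutely irreducible locus the representation exists étale locally. By [BC] Théorème C, its $D_{\rm st}$ is a vector bundle compatible with base change. So $\rho_A$ is semi-stable, and the trace $b$ of Frobenius is analytic on this locus. It is bounded, by weak admissibility. By the Riemann extension theorem and [dJ] 7.3.6, it is algebraic on the normalization of each component meeting the locus.

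At an irreducible point $z$, the function $b$ also lies in the completed local ring. It therefore lies in the local ring, by faithful flatness. Thus a multiple of $U_{\mathfrak p}^2-bU_{\mathfrak p}+\det$ by an element not vanishing at $z$ is an $a$ as in (G2). ∎

Put $\Pi^{\rm an}=\Pi^{\rm la}\hat\otimes_LC$ and $M(\Pi)=\Pi^{\rm an}[\mathfrak m^\infty]$. Let $\mathfrak s_\tau\simeq\mathfrak{sl}_2$ be the $\tau$-factor of the derived algebra of $\mathrm{Lie}\,G_p\otimes C$. It has the standard basis $e,f,h$ and the Casimir element $\Omega_\tau=(h+1)^2+4fe$. A regular $k'$ is *generic* if the $2^g$ sums $\sum_\tau\pm(k'_\tau-1)$ are distinct.

**Lemma 2.** *Let $\Pi$ be good.*

(1) *The analytic functions on $(\mathrm{Spf}\,R)^{\rm rig}$ act on $\Pi^{\rm an}$.*

(2) *The closure of the span of the $\mathrm{Iw}$-algebraic vectors of generic weights contains $\eta\Pi^{\rm an}$.*

(3) *$\Omega_\tau=\Theta_\tau^2$ on $M(\Pi)$.*

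(4) *For generators $a_i$ of $\mathfrak m$, the complex $\Pi\to\bigoplus\Pi[1/a_i]\to\cdots$ of ind-admissible representations resolves $\Pi[\mathfrak m^\infty]$. This holds without (G1) and (G2). In particular, $M$ is an exact functor.*

*Proof.* (1) The dual lattice $\Pi_0^\vee$ is finite over $O[[K']]$, for a uniform open subgroup $K'$. A power of the maximal ideal of $R$ maps it into $\mathfrak m_{K'}\Pi_0^\vee$. That power therefore has norm $<1$ on each Banach module $D_r(K')\otimes\Pi_0^\vee$ of [ST]. So $R$ acts on each of these modules through an affinoid.

(2) Algebraic functions are dense in $\mathcal C^{\rm la}(\mathrm{Iw},\psi)$. There is a non-zero polynomial $z$ in the $\Omega_\tau$ vanishing at the non-generic weights. It has dense image, since distribution algebras are flat over the enveloping algebra. Now apply (G1).

(3) By Lemma 1 and (2), we have $\eta^2(\Omega_\tau-\Theta_\tau^2)=0$ on $\Pi^{\rm an}$.

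(4) The dual of $\Pi$ is a noetherian module on which the $a_i$ act centrally. So its higher Koszul homology for the powers of the $a_i$ forms pro-zero systems. ∎

We now construct a good representation. Let $K_0(Q)\subset K^p$ be the subgroup of Iwahori level at $Q$. Let $\Delta_Q$ be the $p$-part of $\prod_{\mathfrak q\in Q}\mathbb F_{\mathfrak q}^\times$, regarded as a quotient of $K_0(Q)$ by the ratio of the diagonal entries.

For a finite $O[\Delta_Q]$-module $P$ and small $K_p$, let $H^i_Q(K_p,P)$ be the cohomology of $Y_{K_0(Q)K_p}$ with coefficients in $P$, localized at $\bar\rho$. The coefficients are twisted so that the center acts by $\psi$. Let $W^\circ_{k'}$ be an $\mathrm{Iw}$-stable lattice in $W_{k'}$.

**Lemma 3.** *The Hecke action on $H=\eta_0^2H^d_Q(K_p,P)$ comes from an action of $R(\Gamma_Q)$. An element of inertia at $\mathfrak q\in Q$ with image $\delta\in\Delta_Q$ has trace $\delta+\delta^{-1}$. There is $N$, depending only on $d$, with the following property. If $a$ is as in (G2), scaled to act integrally, and $K_p$ is small and normal in $\mathrm{Iw}$, then $\eta_0^Na$ kills $(H\otimes W^\circ_{k'})^{\rm Iw}$.*

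*Proof.* Let $\mathcal W$ be a lattice in a locally algebraic coefficient system, and $\mathcal L$ a finite quotient of it. By Proposition 1, $\eta_0$ kills the torsion of $H^d(\mathcal W)$ and the cokernel of $H^d(\mathcal W)\to H^d(\mathcal L)$. So a Hecke operator vanishing on $H^d(\mathcal W)[1/p]$ kills $\eta_0^2H^d(\mathcal L)$.

The space $H^d(\mathcal W)[1/p]$ consists of cusp forms of regular weight, to which Theorem 0 applies. Take for $\mathcal W$ a sum of copies of $W_{k'}^\circ\otimes O[\Delta_Q]$. At level $K_p$, with $\mathcal L=P$, this gives the first two assertions. At level $\mathrm{Iw}$, with $\mathcal L=W^\circ_{k'}\otimes P$, it gives the last. Indeed, by Hochschild–Serre and Proposition 1, $\eta_0^d$ kills the cokernel of
$$H^d(\mathcal L)\to(H^d_Q(K_p,P)\otimes W^\circ_{k'})^{\rm Iw}.\qquad∎$$

Consider the Banach representation associated with $\varinjlim_{K_p,m}\eta_0^2H^d_\emptyset(K_p,p^{-m}O/O)$. It is good, with $\eta$ a power of $\eta_0$. Condition (G2) is Lemma 3. For (G1), Proposition 1 and Hochschild–Serre show that a fixed power of $\eta_0$ kills the higher Ext groups from finite $\mathrm{Iw}$-modules. It then kills those from all admissible ones, by passage to the limit.

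Let $\tilde H^i$ be the completed cohomology of the tower $X_{K^pK_p}$, with coefficients in $L$. In the same way, a power of $\eta_0$ kills $\tilde H^i$ for $i\ne d$, and factors through an injective representation on $\tilde H^d$. The representation just constructed maps by an $\eta_0$-isomorphism to the $\psi$-part of $\tilde H^d_{\bar\rho}$. We put
$$\Pi_0=\eta_0^N(\tilde H^d_{\bar\rho})^\psi\qquad(N\gg0).$$
This is a good representation for $\Gamma=\Gamma_\emptyset$.

## 3. Dirac complex

Let $k^\sharp$ be obtained from $k$ by replacing each 1 with 3. Put
$$W=W_{k^\sharp}=\bigotimes_{\tau\in I_1}V_\tau\otimes W_2 ,$$
where $V_\tau$ is a twist of the standard representation, with basis $v_1,v_2$, and $W_2$ is the factor at $I_2$. For an $\mathfrak s_\tau$-module $M$, define an operator on $M\otimes V_\tau$ by
$$D_\tau=1+h\otimes h+2e\otimes f+2f\otimes e=\begin{pmatrix}1+h&2f\\2e&1-h\end{pmatrix}.$$
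It commutes with the diagonal action. For $x\in\mathfrak s_\tau$, a direct computation gives
$$D_\tau^2=\Omega_\tau\otimes1,\qquad D_\tau(1\otimes x)+(1\otimes x)D_\tau=2(x\otimes1+1\otimes x).\tag{3.1}$$

Let $M$ be a union of locally analytic representations of $G_p$ over $C$, of compact type and with central character $\psi$. Suppose given commuting endomorphisms $\theta_\tau$ $(\tau\in I_1)$ with $\theta_\tau^2=\Omega_\tau$. Put $\mathfrak s_2=\bigoplus_{\sigma\in I_2}\mathfrak s_\sigma$. We define a $\mathbb Z/2$-graded complex
$$\mathcal K(M)=C^\bullet(\mathfrak s_2,M\otimes W)\otimes\bigotimes_{\tau\in I_1}(C\oplus C\varepsilon_\tau),\qquad\varepsilon_\tau\text{ odd}.$$
Its differential is the sum, with the sign rule, of the Chevalley–Eilenberg differential, the maps $D_\tau-\theta_\tau$ from $1$ to $\varepsilon_\tau$, and the maps $D_\tau+\theta_\tau$ from $\varepsilon_\tau$ to $1$. In spectral sequences we regard it as a 2-periodic complex. Let $\mathcal H(M)$ denote its cohomology.

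Let $\Pi$ be good. On $M(\Pi)$ the ring $R$ acts through the deformation ring of $\rho$. So $\Theta_\tau$ is a $2\times2$ matrix of endomorphisms of $M(\Pi)$. Put $\mathbf S=\bigotimes_{\tau\in I_1}C^2$, and let $\Theta_\tau$ act on $M(\Pi)\otimes\mathbf S$ through the $\tau$-th factor. By Lemma 2 (3), we may take $\theta_\tau=\Theta_\tau$ and define
$$\mathcal H(\Pi)=\mathcal H(M(\Pi)\otimes\mathbf S).$$

**Lemma 4.** (1) *$\mathcal H(M)$ is a smooth representation of $G_p$. For $\sigma\in I_2$, the operator $\Omega_\sigma-(k_\sigma-1)^2$ of $M$ is nilpotent on it.*

(2) *For $\tau\in I_1$, the entries of $\Theta_\tau$ kill $\mathcal H(\Pi)$.*

*Proof.* For $x\in\mathfrak s_\tau$ and $\tau\in I_1$, let $s_x$ be the odd operator $\frac12(1\otimes x)$, in both directions between $1$ and $\varepsilon_\tau$. By (3.1), it is a homotopy from the action of $x$ to zero. For $x\in\mathfrak s_2$ we have Cartan's homotopy. So, for a cycle $c$ and small $x$, the element $\exp(x)c-c$ is the boundary of $\sum_{n\ge1}s_xx^{n-1}c/n!$. The second assertion in (1) is Wigner's lemma.

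For (2), let a traceless matrix $y$ act on the $\tau$-th factor of $\mathbf S$. Use it as an odd operator, with opposite signs in the two directions. The resulting null-homotopic map is $\Theta_\tau y+y\Theta_\tau=\mathrm{tr}(\Theta_\tau y)$. ∎

## 4. Geometric computation of the Dirac cohomology

**Proposition 2.** *The representation $\mathcal H(\Pi_0)$ is a non-zero finite successive extension of copies of $\pi_p=\bigotimes_{\mathfrak p\mid p}\pi_{\mathfrak p}$. Consequently $\Theta_\tau(\rho)=0$ for $\tau\in I_1$.*

The second assertion follows from the first and Lemma 4 (2).

Let $j:\bar{\mathbb Q}\to C$ be an embedding, and let $X_\infty$ be the limit over $K_p$ of the adic spaces of $X_{K^pK_p}\otimes_jC$. The Hodge–Tate period map sends it to $\prod_{\tau\in I_1}\mathbb P^1$, where the $\tau$-th factor is the flag variety of $\mathfrak s_{j\tau}$. Let $\mathfrak g=\mathfrak z\oplus\bigoplus_{\tau\in I}\mathfrak s_\tau$ be the Lie algebra of the Galois group of the tower, tensored with $C$. Let $\mathfrak n^0\subset\mathcal O\otimes\mathfrak g$ be the bundle of nilradicals on the flag variety. Let $\mathcal O^{\rm sm}\subset\mathcal O^{\rm la}$ be the sheaves of smooth and of locally analytic sections of $\hat{\mathcal O}$ on $X_\infty$.

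We use the following results of Rodríguez Camargo ([RC] §§1.1, 4–7).

- **(R1)** $H^i(X_\infty,\mathcal O^{\rm la})=(\tilde H^i)^{\rm an}$, and the sheaves of higher locally analytic vectors of $\hat{\mathcal O}$ vanish.
- **(R2)** $\mathfrak n^0$ kills $\mathcal O^{\rm la}$.
- **(R3)** The Sen operator at $j$ is given, up to sign, by the action of the Hodge cocharacter.
- **(R4)** The pull-back of the equivariant bundle attached to a representation of the Levi subgroup is the corresponding automorphic bundle, tensored with $\hat{\mathcal O}$.

On the $\tau$-th factor, take the coordinate $z$ for which the tautological line is spanned by $u=v_1+zv_2$. Then $f(z)=-1$, $h(z)=2z$ and $e(z)=z^2$. By (R2), $e=zh+z^2f$ on $\mathcal O^{\rm la}$. The horizontal operator
$$\theta_\tau(j)=h+2zf-1$$
is globally defined. It commutes with $z$, with $G_p$ and with the Hecke operators. In the basis $u,v_2$ we find
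$$D=\begin{pmatrix}\theta&2f\\0&-\theta\end{pmatrix}.\tag{4.1}$$
In particular $\theta_\tau(j)^2=\Omega_{j\tau}$. We choose the sign of the Sen operator so that (R3) says that it equals $\frac12\sum_\tau\theta_\tau(j)$ plus a constant on $\Pi_0^{\rm an}$. We write $\theta_\tau$ for $\theta_\tau(j)$ when $j$ is the fixed embedding.

First we compute $\mathcal H(M(\Pi_0))$ for these geometric operators $\theta_\tau$. Form the complex of sheaves $\mathcal K(\mathcal O^{\rm la})$, with $\mathfrak z\oplus\mathfrak s_2$ in place of $\mathfrak s_2$. By (4.1),
$$D-\theta=\begin{pmatrix}0&2f\\0&-2\theta\end{pmatrix},\qquad D+\theta=\begin{pmatrix}2\theta&2f\\0&0\end{pmatrix}.$$
Hence each $\tau$-factor is locally the Koszul complex of $(f,\theta_\tau)$, graded modulo 2. So $\mathcal K(\mathcal O^{\rm la})$ is locally the Chevalley–Eilenberg complex of the Lie algebroid $\mathfrak a=(\mathcal O\otimes\mathfrak g)/\mathfrak n^0$, with coefficients in
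$$\mathcal O^{\rm la}\otimes\bigotimes_\tau\bigl((V_\tau\otimes\mathcal O)/\mathcal Ou\bigr)\otimes W_2 .$$

We show that this complex has cohomology only in degree 0. By (R4), its coefficient sheaf is locally a sum of copies of $\mathcal O^{\rm la}$ as an $\mathfrak a$-module. The same holds for $\mathcal O^{\rm la}\otimes\Lambda^b\mathfrak n^{0\vee}$.

By (R1) and the comparison of group and Lie algebra cohomology [RR], the sheaf $H^i(\mathfrak g,\mathcal O^{\rm la})$ is the limit of the higher direct images of $\hat{\mathcal O}$ from the pro-étale sites. It is therefore $\mathcal O^{\rm sm}$ for $i=0$ and zero for $i>d$ [Sc]. Consider the spectral sequence
$$E_2^{a,b}=H^a(\mathfrak a,\mathcal O^{\rm la}\otimes\Lambda^b\mathfrak n^{0\vee})\Rightarrow H^{a+b}(\mathfrak g,\mathcal O^{\rm la}).$$
If $a$ is the largest degree occurring at a stalk, then $E_2^{a,d}$ survives. Hence $a=0$.

Thus $\mathcal K(\mathcal O^{\rm la})$ has a single cohomology sheaf $\mathcal V$, which is even. It is the sheaf of finite level sections of the automorphic bundle with weight one at $I_1$ and coefficients $W_2$. Indeed, the quotient by the Hodge–Tate line corresponds to the Hodge line. By [H], $H^i(X_\infty,\mathcal V)$ is a direct sum of $K^p$-fixed parts of automorphic representations. By Jacquet–Langlands, $\pi$ occurs in $H^0$.

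The spectral sequence from $H^i(X_\infty,\mathcal V)$ to the hypercohomology degenerates. To see this, note that the differentials of $\mathcal K(\mathcal O^{\rm la})$ are $\mathcal O^{\rm sm}$-linear. The obstructions to lifting the identity of $\mathcal V$ to a morphism $\mathcal V\to\mathcal K(\mathcal O^{\rm la})$ in the derived category are $G_p$-invariant. They lie in subquotients of $H^i(X_\infty,\mathcal End\,\mathcal V)$ with $i>0$.

These groups are semi-simple and have no invariants. For $\mathcal End\,\mathcal V$ has trivial weight at $I_1$, so one-dimensional automorphic representations contribute only to $i=0$. The other automorphic representations are generic at $p$.

On the other hand, compute the hypercohomology by (R1). After inverting $\eta_0$, only $\tilde H^d$ contributes, and its higher $\mathfrak z$-cohomology vanishes. The part with central character $\omega$ therefore comes from $(\tilde H^d)^\psi$.

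Now take local cohomology with respect to large finite sets of operators $T_{\mathfrak r}-T_{\mathfrak r}(\pi)$. It is concentrated in degree 0 on the terms of the complex, by Lemma 2 (4). The same is true on coherent cohomology, where the action is locally finite. By strong multiplicity one we conclude:
$$\mathcal H(M(\Pi_0))\text{ is a non-zero finite successive extension of copies of }\pi_p.\tag{4.2}$$

By Lemmas 2 (3) and 4 (1), it follows that $\Theta_\sigma(\rho)^2=(k_\sigma-1)^2\ne0$ for $\sigma\in I_2$. It remains to compare $\theta_\tau$ with $\Theta_\tau$.

**Lemma 5.** *There is an isomorphism $M(\Pi_0)\simeq M_0\otimes\mathbf S$, compatible with $R$ and $G_p$, under which $\theta_\tau=\Theta_\tau$ for $\tau\in I_1$.*

*Proof.* Extend each $\tau$ to an isomorphism $\tilde\tau:\bar F\to\bar{\mathbb Q}$. Let $\Theta_\tau(j)$ be twice the traceless Sen operator for the embedding $j\tilde\tau:\bar F\to C$.

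Let $\pi'$ be a cusp form of generic weight $k'$. On an open subgroup of the Galois group, the $\pi'$-part of $H^d(X_{\bar{\mathbb Q}},W_{k'})$ is a multiple of a twist of $\bigotimes_{\tau\in I_1}\rho_{\pi'}^{\tilde\tau}$ ([Ne] §5). So $\sum\theta_\tau(j)$ and $\sum\Theta_\tau(j)$ differ on it by a constant. Both are sums of commuting operators with squares $(k'_{j\tau}-1)^2$. The second has $2^d$ distinct eigenvalues. Hence the constant is zero, and $\theta_\tau(j)=\Theta_\tau(j)$ acts through the $\tau$-th factor.

By Lemma 2 (2), the following then hold on $M(\Pi_0)$. The operators $\theta_\tau(j)$ and $\theta_{\tau'}(j')$ commute for $\tau\ne\tau'$. Moreover, for fixed $\tau$, the $\theta_\tau(j)$ satisfy every identity of traceless $2\times2$ matrices whose coefficients are traces of products of the $\Theta_\tau(j)$. Indeed, these traces are analytic functions, and the identities hold on algebraic vectors of generic weight.

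Fix $\tau$. For some $j$ we have $j\tau\in I_2$, and then $\Theta_\tau(j)$ is regular semi-simple at $\rho$. Changing $j\tilde\tau$ by $G_F$ conjugates it by the image of $\rho$, whose Zariski closure contains $SL_2$. So we can choose $A=\Theta_\tau(j_1)$ and $A'=\Theta_\tau(j_2)$ with no common eigenvector at $\rho$.

The relations
$$A^2=\tfrac12\mathrm{tr}A^2,\qquad A'^2=\tfrac12\mathrm{tr}A'^2,\qquad AA'+A'A=\mathrm{tr}AA'$$
present the matrix algebra over the deformation ring of $\rho$, extended to $C$. Hence $\theta_\tau(j_1)$ and $\theta_\tau(j_2)$ define an action of this algebra on $M(\Pi_0)$.

The matrices $A,A',[A,A']$ form a basis of the traceless matrices. Cramer's rule for the trace form expresses $\Theta_\tau$ in this basis by an identity of the above kind. So $\Theta_\tau$ acts as $\theta_\tau$. The actions for different $\tau$ commute, and Morita equivalence gives the lemma. ∎

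By Lemma 5, $\mathcal H(\Pi_0)$ is a sum of $2^d$ copies of $\mathcal H(M(\Pi_0))$. With (4.2), this proves Proposition 2.

## 5. Families of finite slope

Let $J\subset I$ be non-empty and put $J_{\mathfrak p}=J\cap I_{\mathfrak p}$. Let $k'$ be a multiweight with $k'_\sigma\ge2$ for $\sigma\notin J$; the $k'_\tau$ for $\tau\in J$ are arbitrary odd integers. Define $W^J_{k'}$ like $W_{k'}$, but replace the factor at $\tau\in J$ by the character
$$\lambda_{k'_\tau}:\begin{pmatrix}a&*\\0&b\end{pmatrix}\mapsto\tau(a)^{(w-k'_\tau)/2}\tau(b)^{(w+k'_\tau)/2-2}.$$
Let $\mathfrak b_\tau=\langle e,h\rangle$, and let $B_0\subset\mathrm{Iw}$ be the upper triangular subgroup. For an admissible $\Pi$ with central character $\psi$, put
$$F^i(\Pi)=H^i\Bigl(\bigoplus_{\tau\in J}\mathfrak b_\tau\oplus\bigoplus_{\sigma\notin J}\mathfrak s_\sigma,\ \Pi^{\rm la}\otimes W^J_{k'}\Bigr)^{B_0}.$$
The operators $U_{\mathfrak p}=\sum_a\left(\begin{smallmatrix}\varpi_{\mathfrak p}&a\\0&1\end{smallmatrix}\right)$ act on it. A subscript $\alpha$ denotes the generalized eigenspace for $(\alpha_{\mathfrak p})$.

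We vary the weight by twisting with $\prod_{\tau\in J}\tau(b/a)^{\kappa_\tau}$. This character is extended trivially to the uniformizers, and $\kappa$ lies in a small closed polydisc $\mathcal B$. Define a character of $F_{\mathfrak p}^\times$ by
$$\delta_{\mathfrak p}(\varpi_{\mathfrak p}^nu)=U_{\mathfrak p}^n\prod_{\tau\in I_{\mathfrak p}}\tau(\varpi_{\mathfrak p}^nu)^{-(w-k'_\tau)/2}\prod_{\tau\in J_{\mathfrak p}}\tau(u)^{\kappa_\tau}.$$

Let $A$ be an Artin local $L$-algebra carrying deformations of $\rho_{\mathfrak p}$ and $\delta_{\mathfrak p}$. The cohomology of $D_{\rm rig}(\rho_A)(\delta_{\mathfrak p}^{-1})$ is computed by a minimal complex of finite free modules
$$E^0\xrightarrow{\ \partial\ }E^1\to E^2,$$
compatibly with base change. Such complexes also exist locally over affinoids [KPX]. We call an element of $\ker\partial=\mathrm{Hom}(\mathcal R_A(\delta_{\mathfrak p}),D_{\rm rig}(\rho_A))$ a *period*. Consider the following conditions.

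- **(a)** For $\sigma\in I_{\mathfrak p}\setminus J$, $\rho_A$ is $\sigma$-de Rham, with the $\sigma$-weights of $k'$.
- **(b)** For $\tau\in J_{\mathfrak p}$, its $\tau$-Sen polynomial has the roots $\frac{w-k'_\tau}2-\kappa_\tau$ and $\frac{w+k'_\tau}2-1+\kappa_\tau$.
- **(c)** If $J_{\mathfrak p}\ne\emptyset$, then $E^0\neq0$ and the minors of $\partial$ of size $\mathrm{rank}\,E^0$ vanish.

These conditions are given by equations, also over affinoids. For (a), the Sen polynomial is prescribed, and the connection on $D^+_{\rm dif,\sigma}/t^m$ is required to be killed by a fixed polynomial with simple integer roots, for a fixed large $m$.

**Lemma 6.** *Let $\Pi$ be good. There is a finite free module $\mathcal N(\Pi)$ over $L[[\kappa_\tau:\tau\in J]]$, with an action of $\mathbf R$ and the $U_{\mathfrak p}$, having the following properties.*

(1) *$\mathcal N(\Pi)/\kappa=F^0(\Pi[\mathfrak m^\infty])_\alpha$, and $F^i(\Pi[\mathfrak m^\infty])_\alpha=0$ for $i>0$. The functor $\mathcal N$ takes sequences that are exact up to $\eta$-torsion to exact sequences.*

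(2) *Conditions (a), (b), (c) hold over the Artin quotients of the algebra acting on $\mathcal N(\Pi)$.*

(3) *If $\mathcal N(\Pi)\ne0$ and $J_{\mathfrak p}=\emptyset$, then $\rho_{\mathfrak p}$ is semi-stable with Frobenius eigenvalue $\alpha_{\mathfrak p}$.*

*Proof.* Resolve $\Pi$ by finite sums of copies of $\mathcal C(\mathrm{Iw},\psi)$. Passing to locally analytic vectors is exact [ST]. The terms have no higher Lie algebra cohomology, by the Poincaré lemma along the leaves of the subalgebra. So $F^\bullet$ and its deformation over $\mathcal B$ are computed by a complex of unions of Banach $\mathcal O(\mathcal B)$-modules.

The operator $\prod U_{\mathfrak p}$ lifts to this complex and improves the radius of analyticity, so it is compact ([E] §4.2). After shrinking $\mathcal B$, the slope decomposition gives a complex of finite projective $\mathcal O(\mathcal B)$-modules, compatible with base change. So far we have used only admissibility.

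By (G1), $\eta$ kills the higher cohomology of every base change of this complex. Hence $H^0[1/\eta]$ is flat over $\mathcal B$ and commutes with base change. Let $\mathcal N(\Pi)$ be its completion at $(\mathfrak m,\alpha,\kappa=0)$. Applying the $\delta$-functor $F^\bullet_\alpha$ to Lemma 2 (4) gives (1).

Shrink $\mathcal B$ so that the part of $H^0$ through this point is a finite projective direct summand. Let $\mathbb T$ be its Hecke algebra. We may assume that $\eta$ is a unit in $\mathbb T$ and that the $|U_{\mathfrak p}|$ are constant. We may also assume that $\mathbb T$ carries a representation that is absolutely irreducible at every point.

The points $\kappa=n$, with all $n_\tau$ large and sufficiently divisible integers, are Zariski dense in $\mathcal B$. Put $k''=k'+2n$. The operator $f^{k''_\tau-1}$ multiplies the eigenvalues of the integrally normalized $U_{\mathfrak p}$ by $\tau(\varpi_{\mathfrak p})^{1-k''_\tau}$. Since $\Pi$ is unitary, this operator kills the fiber at $n$. The fiber thus consists of smooth $B_0$-fixed vectors of finite slope in $\Pi\otimes W_{k''}$. Such vectors are $\mathrm{Iw}$-fixed, so Lemma 1 applies. It gives (a) and (b) on these fibers.

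If $J_{\mathfrak p}\neq\emptyset$, the two Frobenius eigenvalues there have very different valuations. So the representation is crystalline, and the classical operator $U_{\mathfrak p}\prod\tau(\varpi_{\mathfrak p})^{-n_\tau}$ is a simple root of the characteristic polynomial. Its eigenline gives a period that is non-zero modulo the maximal ideal, whence (c).

As $\mathbb T$ embeds in the product of the algebras acting on these fibers, (2) follows. Assertion (3) follows from [BC], applied to $\mathbb T_{\rm red}$. ∎

Now take $J=I_1$ and $k'=k$. Put
$$\mathcal C(\Pi)=(\mathcal N(\Pi)/\kappa)\otimes_L\mathbf S\otimes\bigotimes_{\tau\in I_1}(C\oplus C\varepsilon_\tau),$$
with the differentials $\mp\Theta_\tau$.

**Lemma 7.** (1) *We have $\mathcal N(\Pi_0)\ne0$.*

(2) *Let $\Pi$ be good. Let $t$ be a polynomial in the $U_{\mathfrak p}$ that kills $\mathcal H(\Pi)^{B_0}$ after the $U_{\mathfrak p}$ are inverted. Then $t^{d+1}$ kills the cohomology of $\mathcal C(\Pi)$.*

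*Proof.* Put $\mathfrak b=\bigoplus_{\tau\in I_1}\mathfrak b_\tau$. Let $\mathbb H$ be the $B_0$-fixed part of the total cohomology of $C^\bullet(\mathfrak b,\mathcal K(M(\Pi)\otimes\mathbf S))$. We compute it in two ways.

First take Lie algebra cohomology. The module $V_\tau$ is an extension of $\lambda_3$ by $\lambda_1$. By Proposition 2 and Lemma 2 (3), $\Omega_\tau$ is locally nilpotent on $M(\Pi)$. It acts by $4$ on $\mathfrak b_\tau$-cohomology with coefficients twisted by $\lambda_3$. So that cohomology vanishes, and we may replace $W$ by $W_k^{I_1}$. On invariant vectors $m\otimes v_1$ we have $D_\tau=0$.

For each $\Pi[\mathfrak m^n]$, the slope decomposition splits $F^i$ into a finite-dimensional part and a part on which $\prod U_{\mathfrak p}-\prod\alpha_{\mathfrak p}$ is bijective. So taking generalized eigenspaces commutes with the spectral sequence. Passing to the limit and using Lemma 6 (1), we see that $\mathbb H_\alpha$ is the cohomology of $\mathcal C(\Pi)$.

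The other spectral sequence has $E_2^i=H^i(\mathfrak b,C)\otimes\mathcal H(\Pi)^{B_0}$, by Lemma 4. These terms vanish for $i>d$, and the Borel subgroup acts trivially on the first factor. This proves (2).

The edge map $\mathbb H\to\mathcal H(\Pi)^{B_0}$ is surjective. Indeed, $C^\bullet(\mathfrak b_\tau,\mathcal K)$ is obtained by taking the fiber of $e$ and then that of $h$. The homotopy $s_e$ splits the first fiber $h$-equivariantly, and $s_h$ splits the second. These splittings commute with the other $\mathfrak b_{\tau'}$.

For $\Pi_0$, Proposition 2 shows that the $U_{\mathfrak p}$ act locally finitely on $\mathbb H$, and that $\alpha$ occurs in $\mathcal H(\Pi_0)^{B_0}$. Hence $\mathbb H_\alpha\neq0$, which proves (1). ∎

*Proof of Claim 1 (1).* By Lemmas 6 and 7 (1), $\rho$ satisfies (a), (b), (c) with $J=I_1$. For $\tau\in I_1$ we have $\Theta_\tau(\rho)=0$. So $\rho$ is $\tau$-Hodge–Tate with a single weight, hence $\tau$-de Rham. Therefore $\rho_{\mathfrak p}$ is de Rham of weight $k$.

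If $J_{\mathfrak p}=\emptyset$, we conclude by Lemma 6 (3). Otherwise, (c) shows that $\alpha_{\mathfrak p}$ is an eigenvalue on $D_{\rm cris}(\rho_{\mathfrak p})$. Since $\det\rho_{\mathfrak p}$ is crystalline, inertia acts unipotently on $WD(\rho_{\mathfrak p})$, hence trivially. ∎

## 6. Local deformation rings

From now until the end of Section 8, we assume that $\pi_{\mathfrak v}$ is special and that $\rho_{\mathfrak v}$ is crystalline. The Frobenius eigenvalues at $\mathfrak v$ are $\alpha_{\mathfrak v}$ and $N\mathfrak v\cdot\alpha_{\mathfrak v}$.

If $I_{\mathfrak v}$ meets $I_1$, put $J=I_1$. Otherwise there is $\sigma_0\in I_{\mathfrak v}$ at which the $\alpha_{\mathfrak v}$-eigenline is not the Hodge line. For if not, weak admissibility would force $\alpha_{\mathfrak v}$ to have the larger of the two valuations. In this case put $J=I_1\cup\{\sigma_0\}$. In both cases $J_{\mathfrak v}\ne\emptyset$. We take $k'=k$.

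For a good $\Pi$, adding $\sigma_0$ to $J$ does not change $\mathcal N(\Pi)/\kappa$. Indeed, the space for $I_1$ is the kernel of $f^{k_{\sigma_0}-1}$ on the space for $J$. This operator takes values in the space with $k_{\sigma_0}$ replaced by $2-k_{\sigma_0}$. If the latter were non-zero, condition (c) for it would say that the $\alpha_{\mathfrak v}$-eigenline is the Hodge line at $\sigma_0$.

For $\mathfrak r\in S$, let $R^\square_{\mathfrak r}$ be the framed deformation ring over $L$ of $\rho_{\mathfrak r}$, with fixed determinant. We define rings $R_{\mathfrak r}$ as follows.

- If $\mathfrak r\nmid p$, put $R_{\mathfrak r}=R^\square_{\mathfrak r}$. It has dimension 3 [BG].
- If $J_{\mathfrak p}=\emptyset$, let $R_{\mathfrak p}$ be the quotient defined by (a). It has dimension $3+\#I_{\mathfrak p}$ ([K], [BG]).
- If $J_{\mathfrak p}\neq\emptyset$, let $R_{\mathfrak p}$ be the quotient of $R^\square_{\mathfrak p}[[U_{\mathfrak p}-\alpha_{\mathfrak p},\kappa_\tau:\tau\in J_{\mathfrak p}]]$ defined by (a), (b), (c).

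In the last case, let $\mathcal Z_{\mathfrak p}\subset\mathbb P(E^0)$ be the scheme of lines killed by $\partial$. The rank of $E^0$ is 1 or 2. If it is 2, then $\rho_{\mathfrak p}$ is crystalline with scalar Frobenius. The map $\mathcal Z_{\mathfrak p}\to\mathrm{Spec}\,R_{\mathfrak p}$ is projective and surjective, with connected closed fiber. It is an isomorphism where $\partial$ has corank one.

**Lemma 8.** *Assume $J_{\mathfrak p}\ne\emptyset$.*

(1) *$\mathrm{Spec}\,R_{\mathfrak p}$ is geometrically irreducible, of dimension at most $3+\#I_{\mathfrak p}+\#J_{\mathfrak p}$.*

(2) *Over the completed local ring of $\mathcal Z_{\mathfrak p}$ at a closed point, $\Theta_\tau$ is triangular in a suitable basis, with diagonal entries $\pm2\kappa_\tau$, for $\tau\in I_1\cap I_{\mathfrak p}$.*

(3) *There is a map $\xi_{\mathfrak p}:R_{\mathfrak p}\to L[[s]]$ giving a de Rham deformation with $\kappa=0$, along which $\partial$ generically has corank one. For $\mathfrak p=\mathfrak v$ we can take $\xi_{\mathfrak v}(U_{\mathfrak v})=\alpha_{\mathfrak v}(1+s)$.*

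*Proof.* The completed local ring of $\mathcal Z_{\mathfrak p}$ at a closed point classifies framed deformations satisfying (a) and (b), together with a line of periods. The residual period is saturated at $\tau\in I_1$, because the two $\tau$-weights are equal. This proves (2). It is also saturated at $\sigma_0$, by our choice.

In terms of $B$-pairs [B], the lattice at $\sigma\in I_{\mathfrak p}\setminus J$ is determined by the Hodge line in the free module $D_{{\rm dR},\sigma}$. This line can be changed freely. The periods do not depend on it, since $\delta_{\mathfrak p}$ has the lower $\sigma$-weight. Forgetting these lines is formally smooth, of constant relative dimension.

So, to find the dimension and the singularity, we may replace the residual Hodge lines by lines different from that of the period. The residual $(\varphi,\Gamma)$-module need no longer be étale, but the period is now saturated everywhere. The deformations become extensions
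$$0\to\mathcal R_A(\delta)\to\mathbf D\to\mathcal R_A(\delta')\to0,\qquad\delta\delta'\text{ fixed}.$$
Conversely, every such extension satisfies (a) and (b). For (a), this is because $H^1(G_{\mathfrak p},t^{k_\sigma-1}B_{\rm dR}^+)=0$.

The character $\delta$ is parametrized by a power series ring $\Lambda$ in the $1+\#J_{\mathfrak p}$ variables $U_{\mathfrak p}-\alpha_{\mathfrak p}$ and $\kappa_\tau$. Let $E'^\bullet$ be the minimal complex computing the cohomology of $\mathcal R_\Lambda(\delta/\delta')$. Its Euler characteristic is $-\#I_{\mathfrak p}$. The extensions are parametrized by the scheme of cocycles in $E'^1$ over $\Lambda$, modulo $E'^0$ and $\mathbb G_m$.

The residual character $\delta/\delta'$ is an unramified twist of $\prod\tau^{k_\tau-1}$. By [KPX] Proposition 6.2.8, $E'^2\neq0$ only if it has the form $|N_{F_{\mathfrak p}/\mathbb Q_p}|\prod\tau^{m_\tau}$ with all $m_\tau\ge1$. So, if $I_{\mathfrak p}$ meets $I_1$, the scheme of cocycles is smooth.

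Otherwise $\mathfrak p=\mathfrak v$, the ring $\Lambda$ has two variables $x_1,x_2$, and $E'^2$ has rank one. By duality, $H^2$ is not free over any non-constant first order deformation of $\delta$. Hence $H^2(E'^\bullet)=\Lambda/(x_1,x_2)$. In a suitable basis, the scheme of cocycles is the hypersurface $x_1c_1+x_2c_2=0$, which is normal.

In both cases $\mathcal Z_{\mathfrak p}$ is normal. Its dimension is $(1+\#J_{\mathfrak p})+\#I_{\mathfrak p}-1+3$, where 3 comes from the framing. Being connected, it is irreducible. The same holds after any finite extension of $L$, which proves (1).

For (3), if $\mathfrak p\ne\mathfrak v$ and $E^0$ has rank one, take the constant deformation. Otherwise $\rho_{\mathfrak p}$ is crystalline with Frobenius $\mathrm{diag}(\alpha_{\mathfrak p},\beta)$. Deform the filtered $\varphi$-module so that its Frobenius becomes $\mathrm{diag}(\alpha_{\mathfrak p}(1+s),\beta(1+s)^{-1})$, and put $U_{\mathfrak p}=\alpha_{\mathfrak p}(1+s)$. Modulo each power of $s$, this is weakly admissible, being a successive extension of copies of the original module. The first eigenline gives a period. The periods modulo $s^2$ are not free of rank 2, so the generic corank is one. ∎

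## 7. Patching

Let $\mathrm{ad}$ be the traceless adjoint representation of $\rho$, and put $r=\dim H^1(G_{F,S},\mathrm{ad}(1))$. Let $F_\infty$ be the field cut out by $\mathrm{ad}$ and $\mu_{p^\infty}$. The Lie algebra of $\mathrm{Gal}(F_\infty/F)$ is reductive, and it acts semi-simply and without invariants on $\mathrm{ad}(1)$. So $H^1(F_\infty/F,\mathrm{ad}(1))=0$. Hence the values on $G_{F_\infty}$ of any non-trivial cocycle span $\mathrm{ad}(1)$.

Choose $\gamma_0\in G_{F(\mu_{p^\infty})}$ with $\rho(\gamma_0)$ regular semi-simple, and a non-zero $x\in\mathrm{ad}$ fixed by it. By the above, there are $\gamma_1,\dots,\gamma_r\in\gamma_0G_{F_\infty}$ such that
$$\text{the forms }c\mapsto\langle c(\gamma_i),x\rangle\text{ are a basis of the dual of }H^1(G_{F,S},\mathrm{ad}(1)).\tag{7.1}$$
Choose sets $Q_n=\{\mathfrak q_{1,n},\dots,\mathfrak q_{r,n}\}$ of primes such that $N\mathfrak q_{i,n}\equiv1\bmod p^n$ and the Frobenius at $\mathfrak q_{i,n}$ tends to $\gamma_i$. Fix a non-principal ultrafilter on the indices $n$. The phrase "almost all $n$" will refer to it.

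The groups $\Gamma_{Q_n}$ need boundedly many generators. So there is a topologically finitely generated group $\Phi$ with maps from the $G_{\mathfrak r}$ $(\mathfrak r\in S)$, elements $\sigma_1,\dots,\sigma_r$, and surjections $\Phi\to\Gamma_{Q_n}$, with the following properties. The surjections are compatible with the $G_{\mathfrak r}$ and with a fixed map $\Phi\to\Gamma_\emptyset$, and $\sigma_i$ maps to a generator of inertia at $\mathfrak q_{i,n}$. One can take the free profinite product of the $G_{\mathfrak r}$ and a free group.

Let $\Gamma_\infty$ be the limit of those finite quotients of $\Phi$ that factor through $\Gamma_{Q_n}$ for almost all $n$. Its quotient by the closed normal subgroup generated by the $\sigma_i$ is $\Gamma_\emptyset$.

Let $R_\infty$ be the deformation ring of $\rho$ as a representation of $\Gamma_\infty$, with fixed determinant. Let $R_\infty^\square$ be its version with projective framings at $S$. It is a power series ring over $R_\infty$ in $3\#S$ variables.

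**Lemma 9.** *$R_\infty^\square$ is a quotient of a power series ring in $r-g$ variables over $\widehat\bigotimes_{\mathfrak r\in S}R^\square_{\mathfrak r}$.*

*Proof.* Let $b$ be a cocycle of $\Gamma_\infty$, with values in a lattice of $\mathrm{ad}$, that is trivial at all $\mathfrak r\in S$. Modulo $p^m$, it is a cocycle of $\Gamma_{Q_n}$ for almost all $n$. By the tame relation, $b(\sigma_i)$ is fixed by $\gamma_i$. So $b(\sigma_i)=b_ix$ for some $b_i\in L$.

Apply the reciprocity law to the cup product of $b$ with an integral class $c$ in $H^1(G_{F,S},\mathrm{ad}(1))$, and pass to the limit. We get
$$\sum_iu_ib_i\langle c(\gamma_i),x\rangle=0,$$
with units $u_i$ independent of $c$. By (7.1) all the $b_i$ vanish, so $b$ comes from $\Gamma_\emptyset$.

Since $\rho$ is totally odd, the Greenberg–Wiles formula shows that the locally trivial classes in $H^1(G_{F,S},\mathrm{ad})$ form a space of dimension
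$$r-g-\sum_{\mathfrak r\in S}h^0(G_{\mathfrak r},\mathrm{ad}).$$
The framings add $\sum h^0(G_{\mathfrak r},\mathrm{ad})$ to the dimension of the relative tangent space. ∎

Let $\Delta=\mathbb Z_p^r$, with generators $\delta_i$, surject onto $\Delta_{Q_n}$ by sending $\delta_i$ to the image of $\sigma_i$. Let $\mathfrak d\subset O[[\Delta]]$ be the augmentation ideal. For a finite free $O$-module $P$ with unipotent action of $\Delta$, put
$$\mathcal P(P)=\varinjlim_{K_p,m}\ \prod\nolimits^{\rm ultra}_n\ \eta_0^2H^d_{Q_n}(K_p,p^{-m}P/P).$$
This is a smooth representation of $G_p$. The ring $R(\Phi)$, the group $\Delta$ and the operators $U_i=(U_{\mathfrak q_{i,n}})_n$ act on it. Choose an eigenvalue $a_i$ of $\rho(\gamma_i)$. Let $\mathfrak m$ be generated by the ideal of $\rho$, by $\mathfrak d$ and by the $U_i-a_i$. Put
$$\eta=2\eta_0\prod_i\bigl(U_i^2-\det\rho(\gamma_i)\bigr)\notin\mathfrak m.$$

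**Lemma 10.** *For large $N$, the representation $\eta^N\mathcal P(P)$ is admissible. The associated Banach representation $\Pi(P)$ is good for $\Gamma=\Phi$, and $R(\Phi)$ acts on it through $R(\Gamma_\infty)$. The functor $\Pi(P)$ is exact in $P$ up to $\eta$-torsion, and $M(\Pi(O))\simeq M(\Pi_0)$.*

*Proof.* First take $P=O$. Let $\mathfrak q$ be a prime with $N\mathfrak q\equiv1\bmod p^m$, and work modulo $p^m$. Let $H$ and $H'$ be the cohomology groups of hyperspecial and of Iwahori level at $\mathfrak q$, with the maps $\iota:H\to H'$ and $\mathrm{tr}:H'\to H$. The Iwahori Hecke algebra contains elements $s$, $U=U_{\mathfrak q}$ and $U'=S_{\mathfrak q}U^{-1}$ satisfying
$$s^2=1,\quad sUs=U',\quad s\iota=\iota,\quad \iota\,\mathrm{tr}=1+s,\quad\mathrm{tr}\,\iota=2,\quad\iota T_{\mathfrak q}=(U+U')\iota .$$
We obtain a map $H[U]/(U^2-T_{\mathfrak q}U+S_{\mathfrak q})\to H'$.

Its cokernel is killed by $U-U'$, because $U-U'=(1+s)U-U'(1+s)$. If $\iota x+U\iota y=0$, applying $s$ gives $(U-U')\iota y=0$. So its kernel is killed by $2(T_{\mathfrak q}^2-4S_{\mathfrak q})=2(U-U')^2$.

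Apply this at each $\mathfrak q_{i,n}$. The groups of level prime to $Q_n$ are finite and independent of $n$. Thus $\mathcal P(O)$ is $\eta$-isomorphic to
$$\mathcal P_0[U_1,\dots,U_r]\big/\bigl(U_i^2-\mathrm{tr}(\gamma_i)U_i+\det\rho(\gamma_i)\bigr),$$
where $\mathcal P_0$ is the admissible representation of Section 2. Since $a_i$ is a simple root at $\rho$, this gives $M(\Pi(O))\simeq M(\Pi_0)$.

By Proposition 1, $\mathcal P$ is exact up to a fixed power of $\eta_0$. Every $P$ is a successive extension of copies of $O$. The property that $\eta^N\mathcal P$ is admissible for some $N$ is stable under extensions and $\eta$-isomorphisms. So is (G1), in its formulation with $\mathrm{Ext}^1$. Condition (G2) follows from Lemma 3, since the exponent there is independent of $n$ and $P$.

Finally, every vector of $\eta^N\mathcal P(P)$ generates a finite $R(\Phi)$-module. Its annihilator is finitely generated and of finite index. So it is the annihilator of the $n$-th component of the vector for almost all $n$. Hence the action factors through $R(\Gamma_\infty)$. ∎

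Put $P_m=O[[\Delta]]/\mathfrak d^m$ and, with $J$ as in Section 6,
$$\mathcal N_\infty=\varprojlim_m\mathcal N(\Pi(P_m)).$$
By Lemmas 6, 7 (1) and 10, this is a non-zero finite free module over $L[[\delta_i-1,\kappa_\tau]]$. This power series ring has $r+\#J$ variables.

## 8. Proof of Theorem 1

We prove Claim 1 (2) by deriving a contradiction. Put $\mathcal N^\square=\mathcal N_\infty\hat\otimes_{R_\infty}R^\square_\infty$. By Lemmas 6 (2) and 9, it is a module over
$$\mathcal A=\Bigl(\widehat\bigotimes_{\mathfrak r\in S}R_{\mathfrak r}\Bigr)[[z_1,\dots,z_{r-g}]].$$
By Section 6,
$$\dim\mathcal A\le(3\#S+g+\#J)+(r-g)=3\#S+\#J+r .$$

The module $\mathcal N^\square$ is finite free over a power series ring in exactly $3\#S+\#J+r$ variables. This ring is finite over the subring generated by the framing variables, the $\kappa_\tau$ and the $\delta_i+\delta_i^{-1}-2$. By Lemma 3, that subring acts through $\mathcal A$. So $\mathcal N^\square$ is finite over $\mathcal A$, and its support contains an irreducible component of $\mathrm{Spec}\,\mathcal A$.

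By Lemma 8 (1), this component is the completed product of all the $\mathrm{Spec}\,R_{\mathfrak p}$ with $J_{\mathfrak p}\neq\emptyset$ and a component of the remaining factors. Define $\xi:\mathcal A\to L[[s]]$ to be $\xi_{\mathfrak p}$ on the former factors and constant on the others. Then $\ker\xi$ lies in the support of $\mathcal N^\square$, and hence in that of $\mathcal N^\square/\kappa$.

Extend scalars to $C$, completing, and consider the complex
$$\mathcal C_\infty=(\mathcal N^\square/\kappa)\otimes\mathbf S\otimes\bigotimes_{\tau\in I_1}(C\oplus C\varepsilon_\tau)$$
with the differentials $\mp\Theta_\tau$. We show that its localization at $\ker\xi$ is both acyclic and not acyclic.

By Proposition 2, $\mathcal H(\Pi_0)$ has no $GL_2(O_{F_{\mathfrak v}})$-fixed vector. By Lemma 10 and the long exact sequences, the same holds for every $\mathcal H(\Pi(P_m))$. On the Iwahori fixed vectors of such a representation, the Hecke operator of the simple reflection is $-1$. So $U_{\mathfrak v}$ is minus the Atkin–Lehner operator, and
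$$U_{\mathfrak v}^2=\omega(\varpi_{\mathfrak v})=\alpha_{\mathfrak v}^2 .$$
Every $B_0$-fixed vector is sent to an Iwahori fixed vector by a power of $\prod U_{\mathfrak p}$.

Put $t=U_{\mathfrak v}^2-\alpha_{\mathfrak v}^2$. By Lemma 7 (2), $t^{d+1}$ kills the cohomology of each $\mathcal C(\Pi(P_m))$. Here we use that $\mathcal N/\kappa$ is the same for $J$ and for $I_1$. These complexes are finite-dimensional, so we may pass to the limit. Thus $t^{d+1}$ kills the cohomology of $\mathcal C_\infty$. Since $\xi(t)\ne0$, the complex $\mathcal C_\infty$ is acyclic at $\ker\xi$.

On the other hand, let $\mathcal Z$ be the fiber product of the pull-backs of the $\mathcal Z_{\mathfrak p}$ to $\mathrm{Spec}\,\mathcal A$. By Lemma 8 (3), the map $\mathcal Z\to\mathrm{Spec}\,\mathcal A$ is an isomorphism over $\ker\xi$. By properness, $\xi$ extends to $\xi':\mathcal A'\to C[[s]]$, where $\mathcal A'$ is the completed local ring of $\mathcal Z$ at a closed point. The map $\mathcal A_{\ker\xi}\to\mathcal A'_{\ker\xi'}$ is faithfully flat.

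By Lemma 8 (2), over $\mathcal A'/\kappa$ and in suitable bases, we have
$$\Theta_\tau=\begin{pmatrix}0&b_\tau\\0&0\end{pmatrix}\qquad(\tau\in I_1).$$
As $\xi$ is de Rham with equal $\tau$-weights, each $b_\tau$ lies in $\ker\xi'$. So the pull-back of $\mathcal C_\infty$ to $\mathcal A'_{\ker\xi'}$ is a direct sum of Koszul complexes, graded modulo 2. They are formed on a non-zero finite module, with elements $b_\tau$ of the maximal ideal. By Nakayama's lemma they are not acyclic.

This contradiction proves Claim 1 (2), and with it Theorem 1, admitting Proposition 1.

## 9. Vanishing outside the middle degree

We prove Proposition 1. Put $\eta_{\mathfrak l}=T_{\mathfrak l}^2S_{\mathfrak l}^{-1}-(\ell+1)^2$. This operator is self-adjoint, so by Poincaré duality we may assume $i<d$. By Hochschild–Serre, it suffices to show that $\prod_{\mathfrak l}\eta_{\mathfrak l}$ kills $H^i(\varprojlim_{K^\ell}X_{K_\ell K^\ell},\mathbb Z/p^m)$ for $i<d$.

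The operator $\eta_{\mathfrak l}$ is the double coset of $\mathrm{diag}(\ell,\ell^{-1})$ minus $\ell(\ell+1)$. It comes from the derived group, so it acts on each connected component of the tower. These components depend only on the derived group and the symmetric domain [De].

We may therefore replace $X$ by the unitary Shimura variety of PEL type with the same derived group. It is defined using $B\otimes_{\mathbb Q}E_0$, for an imaginary quadratic field $E_0$ in which $\ell$ splits ([TX], [Ne] Appendix). At finite level it has a smooth projective model at $\ell$. Let $\mathsf M$ be its geometric closed fiber.

Up to Morita equivalence and duality, the $\ell$-divisible group of the universal abelian scheme on $\mathsf M$ is a product of groups $\mathcal G_{\mathfrak l}$ of height 2. For $d$ of the primes $\mathfrak l$, the group $\mathcal G_{\mathfrak l}$ has dimension one. The others are étale or multiplicative.

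For each of these $d$ primes, define $\Psi_{\mathfrak l}:\mathsf M\to\mathsf M$ by the polarization-preserving quasi-isogeny that is $\ell^{-1}\mathrm{Frob}^2$ on $\mathcal G_{\mathfrak l}$ and the identity on the other factors. These maps are commuting universal homeomorphisms of degree $\ell^2$. The congruence relation for the partial Frobenius ([Ne] Appendix) has the same form as for modular curves. On cohomology it gives
$$\eta_{\mathfrak l}=\Psi_{\mathfrak l}+\ell^2\Psi_{\mathfrak l}^{-1}-\ell^2-1=(\Psi_{\mathfrak l}-1)(1-\ell^2\Psi_{\mathfrak l}^{-1}).$$

Let $\mathsf D_{\mathfrak l}$ be the reduced locus where $\mathcal G_{\mathfrak l}$ is supersingular, and put $\mathsf D=\bigcup\mathsf D_{\mathfrak l}$. Each $\mathsf D_{\mathfrak l}$ is stable under all the $\Psi_{\mathfrak l'}$. On $\mathsf D_{\mathfrak l}$ the kernel of $\mathrm{Frob}^2$ is $\mathcal G_{\mathfrak l}[\ell]$, so $\Psi_{\mathfrak l}$ is the identity there. Filter $\mathsf D$ by the successive unions of the $\mathsf D_{\mathfrak l}$. We see that $\prod(\Psi_{\mathfrak l}-1)$ kills $H^*(\mathsf D,\mathbb Z/p^m)$.

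The complement of $\mathsf D$ is the non-vanishing locus of the Hasse invariant, which is a section of an ample line bundle. It is therefore smooth and affine. By Artin's vanishing theorem, $H^i(\mathsf M,\mathbb Z/p^m)\to H^i(\mathsf D,\mathbb Z/p^m)$ is injective for $i<d$. Hence $\prod\eta_{\mathfrak l}$ kills $H^i(\mathsf M,\mathbb Z/p^m)$ for $i<d$.

This proves Proposition 1 and completes the proof of Theorem 1. ∎
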